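\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,tikz}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\TL}{\mathcal{TL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\jw}[1]{f^{(#1)}}

\begin{document}
\title{Supertransitivity and the arithmetic of the index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

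\begin{abstract}
Jones asked how long the initial arm of a principal graph other than $A_\infty$ can be above index 4.
We prove that its length is $O(h+\sqrt{h\log I})$, where $I$ is the index, $h$ is the degree of $I$ over $\mathbb Q$, and the implied constant is absolute.
In particular, supertransitivity is at most logarithmic in the Mahler measure of the index.
We assume neither finite depth nor anything about the first branch point.
The proof plays two principal graph obstructions against each other: an upper bound on the depth, and a divisibility theorem for the global dimension of a unitary fusion category.
\end{abstract}

\section{Introduction}

A subfactor planar algebra is $k$-supertransitive if it agrees with Temperley-Lieb up to the $k$-box space, or equivalently, if its principal graph starts with an arm of length $k$.
Below index 4, the graphs $D_{2k}$ have arbitrarily long arms.
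Above index 4, the longest known arm outside of Temperley-Lieb has length 7, and belongs to the extended Haagerup subfactor \cite{BMPS}.
Whether there is a bound is a question of Jones \cite[Question 3.2.3]{JonesQT}, repeated in \cite[Question 2]{AMP}.

The question is central to classification, where candidate principal graphs come in infinite families obtained by lengthening the initial arm.
There are two established ways to cut such a family down.
Local obstructions \cite{JonesQT,Snyder,Penneys} apply when the graphs have a special form near the first branch point.
For instance, Penneys \cite{Penneys} uses a quadratic relation to compute the rotational eigenvalue at certain triple and quadruple points.
Number theoretic obstructions \cite{AY,CMS,CG} apply when the graph is fixed apart from the lengths of its arms.
These methods led to the classification up to index $5\frac14$ \cite{AMP}, but we know of no published bound on supertransitivity at any single larger index.

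In this article, we prove a bound for all principal graphs at all indices.
Let $\cP_\bullet$ be a subfactor planar algebra of index $I>4$ which is not Temperley-Lieb, and suppose its first branch point is at depth $n-1$.
The constants $n_0$ and $C$ below are absolute.

\begin{thm*}
If $n\geq n_0$, then $I$ is an algebraic integer, and if $h$ is its degree, then
$$
n\leq C\left(h+\sqrt{h\log I}\right).
$$
(See Theorem \ref{thm:Main}.)
\end{thm*}

The Haagerup, Asaeda-Haagerup and extended Haagerup subfactors have quadratic or cubic index.
By the theorem, a highly supertransitive subfactor with such an index must have $I\geq \exp(cn^2)$.
In general, we get a bound in terms of the Mahler measure $M(I)=\prod\max(1,|I'|)$, where $I'$ runs over the conjugates of $I$.

\begin{cor*}
If $n\geq n_0$, then $n\leq C\log M(I)$. (See Corollary \ref{cor:Mahler}.)
\end{cor*}

We do not obtain a bound independent of both $h$ and $I$, so Jones' question in its absolute form remains open (see Remark \ref{rem:Open}).

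The proof estimates the global dimension $D$ of the even part of $\cP_\bullet$ from both sides.
The upper bound is analytic.

\begin{thm*}
If $n\geq n_0$, then $\cP_\bullet$ has finite depth at most $C(n+\log I)$. (See Theorem \ref{thm:Depth}.)
\end{thm*}

As in \cite{JonesQT,Penneys}, we start from the fact that supertransitivity evaluates certain quadratic tangles on low weight vectors.
We apply it to exponentially many low weight vectors lying a little past the branch point, joined into long chains.
Our estimate for these chains is modelled on second moment calculations for random tensor networks \cite{HNQTWY}, and the conclusion is analogous to Terwilliger's diameter bounds for graphs \cite{Terwilliger}.

The lower bound is arithmetic.

\begin{thm*}
If $V$ is a simple object of a unitary fusion category of global dimension $D$, then $D^2/\dim(V)$ is an algebraic integer. (See Theorem \ref{thm:Divides}.)
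\end{thm*}

With $D$ in place of $D^2$, this is the categorical form of Kaplansky's sixth conjecture, proved for modular categories by Etingof and Gelaki \cite{EG}.
Our proof passes through the integrality of link invariants, known for quantum groups from \cite{MW}, which we establish using harmonic maps to buildings.
The archimedean counterpart of this theory was applied to modular categories by Godfard \cite{Godfard}.

The vertices on the initial arm have dimensions $[1],\dots,[n]$, and as polynomials in $q$, these have a least common multiple of degree of order $n^2$.
Unless $h$ is comparable to $n$, divisibility therefore forces $\log D$ to grow quadratically in $n$, while the depth bound allows only linear growth.

\section{Background}\label{sec:Background}

See \cite{JonesPA,JonesQT} for subfactor planar algebras and their principal graphs.

\subsection{Notation for planar algebras}

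The modulus of $\cP_\bullet$ is $\delta=q+q^{-1}$ with $q>1$, so $I=\delta^2$, and $[k]=(q^k-q^{-k})/(q-q^{-1})$.
Note that $[k+1]\geq q^k$.
We write $\TL_\bullet$ for the Temperley-Lieb subalgebra, $\jw{k}$ for the Jones-Wenzl projections, and $\Gamma$ for the principal graph.
We let $n$ be the least integer with $\cP_{n,\pm}\neq\TL_{n,\pm}$.
Outside of Section \ref{sec:Divides}, the letters $c,C$ denote positive absolute constants which may change from line to line, and we assume that $n$ exceeds a large absolute constant $n_0$.

The trace $\Tr$ is not normalized, and $\|x\|_1=\Tr|x|$.
The norm $\|x\|_2=\Tr(x^*x)^{1/2}$ is invariant under rotation.
Suppose two boxes $x,y$ are joined along $j\leq n-1$ consecutive strands, and both absorb $\jw{j}$ on these strands.
Since $\jw{j}$ is a minimal projection, the resulting box $x\circ y$ satisfies
\begin{equation}\label{eqn:Glue}
\|x\circ y\|_2^2=\frac{\|x\|_2^2\,\|y\|_2^2}{[j+1]}.
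\end{equation}

Let $\cC$ be the even part of $\cP_\bullet$.
Its simple objects $U\in\Irr(\cC)$ are the even vertices of $\Gamma$, and we write $d_U$ for their dimensions.
For even $k$ and $x\in\cP_{k,+}$, define $p(x)\in\ell^1(\Irr(\cC))$ by $p(x)(U)=\Tr(z_Ux)$, where $z_U$ is the central projection corresponding to $U$.
Then $\|p(x)\|_1\leq\|x\|_1$, and $p(K^*K)=p(KK^*)$ for any box $K$ with even numbers of strands at the top and bottom.

For even $j$, let $p_j$ be the probability measure $p(\jw{j})/[j+1]$.
We identify a measure $\phi$ with the element $\sum_U\phi(U)d_U^{-1}U$ of the fusion algebra, and write $*$ for the resulting product.
It satisfies $\|\phi*\psi\|_1\leq\|\phi\|_1\|\psi\|_1$, and the $p_j$ commute with each other.

\subsection{Supertransitivity and annular multiplicities}

A \underline{low weight vector} is a box which is killed by every cap.
It absorbs the Jones-Wenzl projection on any set of consecutive strands.
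The \underline{annular multiplicity} $a_m$ is the dimension of the space of low weight vectors in $\cP_{m,\pm}$.
Let $\tau$ be the linear functional on even polynomials in $X=z+z^{-1}$ given by $\tau(X^{2j})=\dim\cP_{j,+}$.
Jones' formula \cite{JonesAnn} says that $a_m=\tau(z^{2m}+z^{-2m})$ for $m\geq2$.

\begin{lem}\label{lem:Many}
We have $q\geq1.08$ and $\delta\leq q^{10}$.
There is an absolute $c_1>0$ such that $a_m\geq\exp(c_1n)$ for some $m$ with $n\leq m\leq n+n/400$.
\end{lem}
\begin{proof}
Since $\delta>2$, the graph $\Gamma$ is not $D_{n+2}$.
So the branch point lies on one of the following subgraphs: a double edge with one further edge attached, the star with arms of lengths $1,1,1,2$, or the star $E_{10}$ with arms of lengths $1,2,6$.
All three have norm greater than $2.006$.
Thus $\delta>2.006$, which gives the first two claims, and there are at least $c(2.006)^{2j}$ loops of length $2j$ at the branch point.

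The number of these loops is $\tau(g)$, where $g=(z^{n-1}+z^{n-3}+\dots+z^{1-n})^2X^{2j}$.
The same functional for $\TL_\bullet$ counts loops on $A_\infty$, so its value on $g$ is at most $4^j$.
The two functionals differ by $a_m$ on $z^{2m}+z^{-2m}$ if $m\geq n$, and agree if $m<n$.
The coefficients of $g$ are at most $n^24^j$, so
$$
c(2.006)^{2j}\leq 4^j\Big(1+n^2\sum_{n\leq m<n+j}a_m\Big).
$$
Now take $j=\lfloor n/400\rfloor$.
\end{proof}

We will use the fusion identity \cite{KL}
\begin{equation}\label{eqn:Fuse}
\jw{e}\otimes\jw{e}=\sum_{x=0}^e\kappa_xY_xY_x^*,
\qquad
\kappa_x=\frac{[2x+1]!\,[e]!^2}{[e+x+1]!\,[e-x]!\,[x]!^2}.
\end{equation}
Here the trivalent vertex $Y_x$ joins the $e-x$ innermost strands of the two copies of $\jw{e}$, and puts $\jw{2x}$ on the others.
As $q\geq1.08$, the ratio of $[j]!$ to $q^{j(j-1)/2}(1-q^{-2})^{-j}$ lies between $c$ and $1$.
Hence $[e+1]\kappa_x\leq Cq^x$.

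\subsection{Quadratic tangles}

Fix $m$ as in Lemma \ref{lem:Many}, and let $G_1,\dots,G_N$ be an orthonormal basis of the low weight vectors of either shading, so $N=a_m$.
For $0\leq j\leq2m$, draw each $G_\alpha$ with the same $j$ consecutive strands at the bottom and the other $2m-j$ at the top, and set
$$
\rho_j=\frac1N\sum_\alpha G_\alpha^*G_\alpha\in\cP_{j,\pm}.
$$
This is a positive element of trace 1.

\begin{lem}\label{lem:Purity}
\mbox{}
\begin{enumerate}[(1)]
\item If $j\leq n-1$, then $\Tr(\rho_j^2)=1/[j+1]$.
\item If $2m-j\leq n-1$, then $\Tr(\rho_j^2)=1/(N[2m-j+1])$.
\item If $j\geq n$, then $\Tr(\rho_j^2)\leq\delta^{j-n+1}/[n]$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), minimality of $\jw{j}$ gives $\rho_j=\jw{j}/[j+1]$.
In (2), for the same reason, $G_\alpha G_\beta^*$ is $\jw{2m-j}/[2m-j+1]$ if $\alpha=\beta$ and zero otherwise.
For (3), closing the last strand of $\rho_j$ gives $\rho_{j-1}$, so $\rho_j\leq\delta\,\rho_{j-1}\otimes1$ by the Pimsner-Popa inequality \cite{PP}.
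Thus $\Tr(\rho_j^2)\leq\|\rho_j\|\leq\delta^{j-n+1}\|\rho_{n-1}\|$.
\end{proof}

\section{An obstruction from depth}\label{sec:Depth}

\begin{thm}\label{thm:Depth}
If $n\geq n_0$, then $\Gamma$ has depth at most $C(n+\log I)$, and the global dimension $D=\sum_Ud_U^2$ of $\cC$ satisfies
$$
\log D\leq C(n+\log I)\log I.
$$
\end{thm}

We will construct many boxes $K$ with more strands at the top than at the bottom, such that the averages of $K^*K$ and $KK^*$ are both close to Temperley-Lieb.
Since $p(K^*K)=p(KK^*)$, this gives an approximate linear relation among the $p_j$, which says that the random walk on $\Gamma$ has stopped moving outwards.

\subsection{Chains of low weight vectors}

Fix an integer $B\geq7/c_1$, and put
$$
\epsilon=\frac1{n^4q},\qquad e=2\left\lfloor\frac n6\right\rfloor,\qquad L=2\left\lceil B\left(1+\frac{\log q}n\right)\right\rceil.
$$
Let $r$ be the least even integer with $q^r\geq q^2n^{6B+10}$.
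For $n\geq n_0$, we have $r\leq n/100$, $n^{3L}\leq n^{6B+6}q$, $q^r\leq q^4n^{6B+10}$, and $N^{-L/2}\leq\exp(-7n)q^{-7}$.
Therefore
\begin{equation}\label{eqn:Parameters}
n^{3L}q^{-r}\leq\epsilon
\qquad\text{and}\qquad
n^{2L}q^r\left(N^{-L/2}+q^{-n/20}\right)\leq\epsilon.
\end{equation}

\begin{defn}
A \underline{chain} is a box of the form
$$
K=[e+1]^{(L-1)/2}\;
\begin{tikzpicture}[baseline=-.1cm]
\draw (0,0)--(3.3,0); \draw (4.3,0)--(5.6,0);
\node at (3.8,0) {$\cdots$};
\foreach \x/\i in {0/1,2/2,5.6/L}{
 \draw (\x,-.8)--(\x,.8);
 \filldraw[fill=white,thick] (\x-.5,-.4) rectangle (\x+.5,.4);
 \node at (\x,0) {$G_{\alpha_{\i}}$};
 \node at (\x,1) {\scriptsize $t_{\i}$};
 \node at (\x,-1) {\scriptsize $b_{\i}$};}
\foreach \x in {1,2.9,4.7}{\node at (\x,.2) {\scriptsize $e$};}
\end{tikzpicture}
$$
where the leftmost region is unshaded, and each $G_{\alpha_i}$ is a basis vector of the appropriate shading.
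Let $s_i\in\{e,2e\}$ be the number of horizontal strands at the $i$-th box.
We take $b_i=t_i=m-s_i/2$ for $i\geq2$, and
$$
b_1=m-e/2-r,\qquad t_1=m-e/2+r.
$$
\end{defn}

The number $k=\sum b_i$ is even, $n\leq k\leq2Ln$, and $\sum t_i=k+2r$.
By \eqref{eqn:Glue}, $\|K\|_2=1$.
Averaging over the $N^L$ chains gives positive elements of trace 1,
$$
T=N^{-L}\sum K^*K\in\cP_{k,+},\qquad T'=N^{-L}\sum KK^*\in\cP_{k+2r,+}.
$$
Let $E$ be the trace preserving conditional expectation onto Temperley-Lieb.

\begin{prop}\label{prop:Chain}
We have $\|T-E(T)\|_1\leq2\epsilon$ and $\|T\|_2\leq n^{2L}q^{-k/2}$.
The same holds for $T'$, with $k+2r$ in place of $k$.
\end{prop}
\begin{proof}
In $K^*K$, each horizontal cable of $K$ lies next to its mirror image.
Apply \eqref{eqn:Fuse} to these $L-1$ pairs of cables.
This gives $T=\sum_xT_x$, where $x=(x_1,\dots,x_{L-1})\in\{0,\dots,e\}^{L-1}$.
Put $x_0=x_L=0$ and $u_i=x_{i-1}+x_i$.

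In $T_x$, the $i$-th box is joined to its adjoint along $t_i+s_i-u_i$ consecutive strands.
After averaging over $\alpha_i$, this pair becomes $\rho_{b_i+u_i}$.
So $T_x$ is $\prod_i[e+1]\kappa_{x_i}$ times a row of the boxes $\rho_{b_i+u_i}$, with neighbors joined through $\jw{2x_i}$.
Attaching a Jones-Wenzl projection does not increase the 2-norm, and $2x_i\leq n-1$.
Thus \eqref{eqn:Glue} and the bound on $\kappa_x$ give
\begin{equation}\label{eqn:Weights}
q^k\|T_x\|_2^2\leq C^L\prod_{i=1}^Lw_i,\qquad\text{where } w_i=q^{b_i}\Tr\big(\rho_{b_i+u_i}^2\big).
\end{equation}
Call $i$ \underline{low} if $b_i+u_i\leq n-1$, \underline{high} if $t_i+s_i-u_i\leq n-1$, and \underline{middle} otherwise.
By Lemma \ref{lem:Purity},
$$
w_i\leq
\begin{cases}
q^{-u_i}&\text{if $i$ is low,}\\
N^{-1}q^{b_i-t_i}q^{-(s_i-u_i)}&\text{if $i$ is high,}\\
q^{-n/10}&\text{if $i$ is middle.}
\end{cases}
$$
For the last line, we have $b_i+u_i\leq2m-n$, so $w_i\leq q^{b_i-n+1}\delta^{2(m-n)+1}$.
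Using $\delta\leq q^{10}$ and $b_i\leq m-e/2+r$, the exponent of $q$ is at most $21n/400-n/6+r+12\leq-n/10$.

If every $i$ is low, then $T_x\in\TL_{k,+}$ and $\prod w_i\leq1$.
Otherwise, either every $i$ is high, or some $i$ is middle, or a low index is adjacent to a high index.
In the last case, let $x_j$ be the label between them.
The low index contributes at most $q^{-x_j}$, and the high index has $s_i-u_i\geq e-x_j$, so together they contribute a factor $q^{-e}$.
In all three cases,
$$
\prod w_i\leq q^{2r}\max\left(N^{-L},q^{-n/10}\right).
$$

Each $T_x$ is supported under $y=\jw{b_1}\otimes\dots\otimes\jw{b_L}$, and $\Tr(y)\leq C^Lq^k$.
Hence $\|T_x\|_1\leq C^Lq^{k/2}\|T_x\|_2$.
There are at most $n^L$ terms.
By \eqref{eqn:Parameters} and \eqref{eqn:Weights}, those which are not everywhere low contribute at most $\epsilon$ to $\|T\|_1$, and at most $\epsilon$ to $q^{k/2}\|T\|_2$.
Both claims for $T$ follow, since $E$ is a contraction for $\|\cdot\|_1$.
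The estimates remain valid when the $b_i$ and $t_i$ are exchanged, which gives the claims for $T'$.
\end{proof}

\subsection{An almost invariant measure}

\begin{prop}\label{prop:Invariant}
There is a probability measure $\phi$ on $\Irr(\cC)$, supported at depth at most $4k$, with $\|p_2*\phi-\phi\|_1\leq9\epsilon$.
\end{prop}
\begin{proof}
Let $z_j$ be the minimal central projection of $\TL_{k,+}$ corresponding to $\jw{j}$, and put $\alpha_j=\Tr(z_jT)$.
Then $p(E(T))=\sum_j\alpha_jp_j$.
In Temperley-Lieb, the projection $y$ above is a sum of at most $(2n)^L$ minimal projections.
So $z=\sum_{j\leq k-2r}z_j$ satisfies $\Tr(yz)\leq n^{2L}q^{k-2r}$, and
$$
\sum_{j\leq k-2r}\alpha_j\leq\|T\|_2\Tr(yz)^{1/2}\leq n^{3L}q^{-r}\leq\epsilon.
$$
In the same way, $p(E(T'))=\sum_j\beta_jp_j$ with $\sum_{j\leq k}\beta_j\leq\epsilon$.
Discard these two tails and renormalize.
Now $\alpha$ is a probability measure on the even integers in $(k-2r,k]$, and $\beta$ is one on the even integers in $(k,k+2r]$.
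Since $p(T)=p(T')$, Proposition \ref{prop:Chain} gives
\begin{equation}\label{eqn:Relation}
\Big\|\sum_ig_i(p_{i+2}-p_i)\Big\|_1=\Big\|\sum_j(\beta_j-\alpha_j)p_j\Big\|_1\leq8\epsilon,
\end{equation}
where $g_i=\sum_{j>i}(\beta_j-\alpha_j)$ for even $i$.
Note that $g_i\geq0$, $g_k=1$, and $g_i=0$ unless $|i-k|<2r$.

By the Temperley-Lieb fusion rules, one of $\jw{i+2}\otimes\jw{j}$ and $\jw{i}\otimes\jw{j+2}$ is a subobject of the other.
The ratio of their dimensions is $1+O(q^{-2\min(i,j)})$.
Hence $\|p_{i+2}*p_j-p_i*p_{j+2}\|_1\leq\epsilon$ when $i,j\geq n/2$.
Put $\psi=\sum g_ip_i/\sum g_i$.
Convolving \eqref{eqn:Relation} with $p_j$, we get
$$
\|\psi*p_{j+2}-\psi*p_j\|_1\leq9\epsilon\qquad\text{for }j=k-2\text{ and }j=k.
$$
Since $p_2*p_k$ is a convex combination of $p_{k-2},p_k,p_{k+2}$, we may take $\phi=\psi*p_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Depth}]
Put $R=4k\leq C(n+\log q)$.
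Let the fusion algebra act by left multiplication on $\ell^2(\Irr(\cC))$, in which the simple objects are orthonormal.
Let $P$ be the compression of $p_2$ to the span of the vertices at depth at most $R$.
The sum of the dimensions of these vertices is at most $\delta^R$.
So on this span, the $\ell^1$ norm of a measure is at most $\delta^R$ times its Hilbert space norm.

The operator $P$ is an $\ell^1$ contraction, and $\|P\phi-\phi\|_1\leq9\epsilon$.
Thus $\|P^t\phi\|_1\geq1/2$ for $t=\lfloor1/(18\epsilon)\rfloor$.
As $\phi$ has Hilbert space norm at most 1, we get $\|P\|^t\geq\delta^{-R}/2$.
Hence a nonnegative unit Perron-Frobenius eigenvector $\xi$ of $P$ satisfies
\begin{equation}\label{eqn:Energy}
1-\langle p_2\xi,\xi\rangle\leq C\epsilon R\log\delta.
\end{equation}

By \cite{NY}, the ind-object $Z=\bigoplus_UU\otimes\overline U$ has a unitary half-braiding $\sigma$, for which $\Hom(\one,Z)$ is the regular representation of the fusion algebra.
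That is, viewing $\xi$ as an isometry $\one\to Z$, we have $(\xi^*\otimes\id_U)\sigma_U(\id_U\otimes\xi)=d_U^{-1}\langle U\xi,\xi\rangle$ for simple $U$.
For any object $U$, consider the operator norm
$$
\ell(U)=\|\sigma_U(\id_U\otimes\xi)-\xi\otimes\id_U\|.
$$
It is subadditive on tensor products, and does not increase on passing to subobjects.
For simple $U$, we have $\ell(U)^2=2-2d_U^{-1}\langle U\xi,\xi\rangle$.

Suppose $U$ is a vertex at depth $2R+2$.
Then $\langle U\xi,\xi\rangle=0$, and $U$ is a subobject of the $(R+1)$-st tensor power of $\jw{2}$.
By \eqref{eqn:Energy},
$$
2=\ell(U)^2\leq(R+1)^2\ell(\jw{2})^2\leq C\epsilon R^3\log\delta\leq C/n,
$$
which is false for $n\geq n_0$.
So the depth is at most $2R+1$, and $D\leq(\sum_Ud_U)^2\leq\delta^{4R}$.
\end{proof}

\section{An obstruction from divisibility}\label{sec:Divides}

In this section, $\cC$ is any unitary fusion category, and $D$ is its global dimension.

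\begin{thm}\label{thm:Divides}
For every simple object $V$ of $\cC$, the number $D^2/d_V$ is an algebraic integer.
\end{thm}

Fix a prime $p$ and a field isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$.
\emph{Throughout this section, $|\cdot|$ is the resulting $p$-adic absolute value on $\mathbb C$, and constants may depend on it and on $\cC$.}
It suffices to show $|D^2/d_V|\leq1$.

The Drinfeld center $\cB$ of $\cC$ is a unitary modular category of global dimension $D^2$ \cite{Mueger}.
Dimensions are algebraic integers, twists are roots of unity, and $\cB$ is defined over a number field \cite{ENO,EGNO}.
For $X\in\cB$, let $\Omega_X\in\End(X)$ be the sum over $Z\in\Irr(\cB)$ of $d_Z$ times a $Z$-colored loop encircling $X$.
By modularity,
\begin{equation}\label{eqn:Kirby}
D^{-2}\Omega_X\text{ is the projection onto the $\one$-isotypic part of $X$.}
\end{equation}
If $t\in\End(X)$, then $\Tr(t^j)=\sum_\lambda c_\lambda\lambda^j$, where $\lambda$ runs over the distinct eigenvalues of $t$.
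Each $c_\lambda$ is a sum of dimensions, hence a nonzero algebraic integer.
It follows that
\begin{equation}\label{eqn:Radius}
\limsup_{j\to\infty}|\Tr(t^j)|^{1/j}=\max_\lambda|\lambda|\geq|\Tr(t)|.
\end{equation}

We bound the values of links in $\cB$, then of arbitrary ribbon graphs, and finally, with a sharp constant, of the ribbon graphs which see $\cC$.

\subsection{Links}

We use the theory of pluriharmonic maps to buildings \cite{GS,Katzarkov,Eyssidieux}; see \cite[Section 10]{BBT} for a treatment in terms of norms.
Let $W$ be a semisimple local system over a finite extension of $\mathbb Q_p$ on a smooth connected complex projective variety.
Then $W$ has a pluriharmonic norm, whose \underline{characteristic polynomial} is monic of degree $\operatorname{rank}W$, with holomorphic symmetric differentials as coefficients.
Write $\theta_W(v)$ for its multiset of roots at a tangent vector $v$.
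We need the following properties.
\begin{enumerate}[(H1)]
\item $\theta_W$ depends only on $W$, and takes direct sums to unions.
\item $\theta_W$ is compatible with pullback along morphisms of such varieties.
\item If $\theta_W$ is identically zero, then $W$ has bounded monodromy.
\end{enumerate}
Our local systems come from unitary representations, so they and all their pullbacks are semisimple.

Let $(X_i)_{i\in S}$ be a finite family of simple objects of $\cB$, and let $Y$ be simple.
The pure braid group acts on $\Hom(Y,\bigotimes X_i)$, and the full twist on any set of strands has finite order.
When $\#S\geq3$, configurations $z=(z_i)_{i\in S}$ of distinct points of the complex plane, modulo affine maps, form the moduli space $M_{0,\#S+1}$.
Normalizing two of the points gives a local system on this space, well defined up to a character of finite order.
It has finite local monodromy along the boundary of $\overline M_{0,\#S+1}$.

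Given any point of $\overline M_{0,\#S+1}$, Kawamata's covering construction \cite{Kawamata} provides a smooth projective Galois cover to which the local system extends, and which near that point just extracts roots of the boundary coordinates.
By (H1) and (H2), applied to common refinements, the multisets $\theta$ descend to $M_{0,\#S+1}$.
They do not depend on the cover, and depend on the representation only through its restriction to a finite index subgroup.
Write $\theta_Y(z,v)$ for the multiset at the configuration $z$ with velocity $v=(v_i)_{i\in S}$.
Fix $k\geq1$, and put
$$
s_S(z,v)=\sum_Y\frac{d_Y}{\prod_id_{X_i}}\sum_{\theta\in\theta_Y(z,v)}\theta^k,
$$
with $s_S=0$ if $\#S\leq2$.
This is holomorphic in $z$, and is a homogeneous polynomial of degree $k$ in $v$.
Limits and estimates for $s_S$ refer to the usual absolute value $|\cdot|_\infty$.

\begin{lem}\label{lem:Limits}
\mbox{}
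\begin{enumerate}[(1)]
\item $|s_S(z,v)|_\infty\leq C_S\max_{i\neq j}|(v_i-v_j)/(z_i-z_j)|_\infty^k$.
\item If $v_i=0$ and $z_i\to\infty$, then $s_S\to s_{S\setminus\{i\}}$.
\item Replace each $z_i$ by a cluster of $m_i$ points $z_i+\epsilon w_{i,a}$, all with label $X_i$ and velocity $v_i$.
As $\epsilon\to0$, the function $s$ of the new configuration tends to a convex combination of the values of $s$ at $(z,v)$, in which each $X_i$ is replaced by a simple summand of $X_i^{\otimes m_i}$, and points with $m_i=0$ are omitted.
The limit does not depend on $w$.
\end{enumerate}
\end{lem}
\begin{proof}
Local coordinates on $\overline M_{0,\#S+1}$ can be chosen to be ratios of differences $z_i-z_j$.
The differential $s_S$ is holomorphic once each boundary coordinate $t$ is replaced by a root $u=t^{1/R}$, and $du=R^{-1}u\,d\log t$.
This gives (1).

In (2) and (3), $d\log t$ stays bounded on our tangent vectors, so $du\to0$.
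Thus the tangent vectors converge in the cover, and the limit is tangent to a copy of the smaller moduli space in the boundary.
Up to passing to a finite index subgroup, the monodromy along this copy is the action of the braids on the strands other than $i$ in (2), and of the cabled braids in (3).
Apply (H2) to a resolution of the closure of this copy, and decompose the representation using (H1).
In (2), we get $\dim\Hom(Y,Y'\otimes X_i)$ copies of the representation with output $Y'$, and $\sum_Yd_Y\dim\Hom(Y,Y'\otimes X_i)=d_{Y'}d_{X_i}$.
In (3), the labels $(Y_i)$ occur with weight $\prod_i\dim\Hom(Y_i,X_i^{\otimes m_i})\,d_{Y_i}/d_{X_i}^{m_i}$.
\end{proof}

\begin{prop}\label{prop:Links}
Every framed link $\Lambda$ colored by objects of $\cB$ has value $|\langle\Lambda\rangle|\leq1$.
\end{prop}
\begin{proof}
Put $c_S=\sum_{S'\subseteq S}(-1)^{\#(S\setminus S')}s_{S'}$, so that $s_S=\sum_{S'\subseteq S}c_{S'}$.
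We claim that $c_S=0$ if $\#S>2k$.
Since $c_S$ has degree $k$ in $v$, we may assume $v$ is supported on a set $J$ with $k$ elements.
Fix $v$ and $(z_j)_{j\in J}$, and regard $c_S$ as a function of the $z_i$ with $i\notin J$.
By Lemma \ref{lem:Limits}(1), it is bounded by a constant times $1+\max_{i\notin J,j\in J}|z_i-z_j|_\infty^{-k}$.
In particular, it extends holomorphically across the diagonals $z_i=z_{i'}$.
By (2), it tends to zero as any $z_i\to\infty$.
So it is a linear combination of products
$$
\prod_{i\notin J}(z_i-z_{j(i)})^{-n_i}\qquad\text{with }j(i)\in J\text{ and all }n_i\geq1.
$$
By Cauchy's formula on circles of radius $\epsilon$, the coefficient of such a product is $O(\epsilon^{\sum n_i-k})$.
As $\sum n_i\geq\#S-k>k$, the coefficient vanishes, proving the claim.

Now fix any $S$, $z$ and $v$, and let $F((m_i)_{i\in S})$ be the limit in Lemma \ref{lem:Limits}(3).
It is the sum of the limits of the $c_{S'}$, over subsets $S'$ of the clustered configuration with at most $2k$ elements.
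Each of these limits depends only on how many points $S'$ has in each cluster.
Hence $F$ is a polynomial in the $m_i$ with $F(0)=0$.
But $\cB$ has finitely many simple objects, so $F$ is bounded on nonnegative integer vectors.
Thus $F=0$, and $s_S=F(1,\dots,1)=0$.

This holds for all $k$, and the weights in $s_S$ are positive, so every $\theta_Y$ is zero.
By (H3), all eigenvalues $\lambda$ of pure braids satisfy $|\lambda|\leq1$.
Finally, a framed link with simple colors is the closure of a braid, a power of which is pure, and the framing contributes a root of unity.
Now use \eqref{eqn:Radius}.
\end{proof}

\subsection{Ribbon graphs}

The next lemma uses invariant theory, in the spirit of Meir's approach to Hopf algebras \cite{Meir}.
We need Schrijver's theorem \cite[Theorem 1]{Schrijver}: if a graded $*$-subalgebra of the mixed tensor algebra of a finite dimensional Hilbert space contains the identity matrix and is closed under contractions, then it is the algebra of invariants of a group of unitaries.

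\begin{lem}\label{lem:Graphs}
Given finitely many morphisms in $\cB$, there is a $C$ such that every closed ribbon graph $\Lambda$ with $v$ coupons, each labelled by one of these morphisms, satisfies $|\langle\Lambda\rangle|\leq C^v$.
\end{lem}
\begin{proof}
For simple $a,b,c$, put $H_{ab}^c=\Hom(a\otimes b,c)$, and identify its dual with $\Hom(c,a\otimes b)$ using the trace.
Fix bases of these spaces.
By decomposing the given morphisms and using the ultrametric inequality, we may assume that all edges have simple colors, and all coupons are basis vectors.
Edges colored by $\one$ may be omitted.

Leaving the coupons of such a graph empty defines a mixed tensor on $H=\bigoplus H_{ab}^c$.
The mirror image defines the adjoint tensor.
Let $\mathcal A$ be generated by these tensors and the projections onto the $H_{ab}^c$, under linear combinations, tensor products and contractions.
To contract two coupons, isotope them until they face each other.
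By \eqref{eqn:Kirby}, the sum over dual bases then replaces them by $D^{-2}\Omega$ on three parallel strands.
So by Proposition \ref{prop:Links},
\begin{equation}\label{eqn:Contract}
\text{a complete contraction of graphs with $u$ coupons has absolute value at most $|D|^{-u}$.}
\end{equation}

By Schrijver's theorem, $\mathcal A$ is the algebra of invariants of a group $G$.
This group preserves each $H_{ab}^c$, the unit constraints and the $6j$-symbols, so its elements are tensor structures on the identity functor of $\cB$.
There are finitely many of these up to isomorphism, by Ocneanu rigidity \cite{ENO}.
Hence each element of some finite index subgroup of $G$ acts on the $H_{ab}^c$ by scalars of the form $\lambda_a\lambda_b/\lambda_c$, with $\lambda_\one=1$.

Call a tensor product of basis vectors \underline{balanced} if each nontrivial color occurs equally often as an input and as an output.
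A balanced product has a finite $G$-orbit.
The coupons of $\Lambda$ form a balanced product.
By Gordan's lemma, up to reordering, this product is $e_1\otimes\dots\otimes e_l$, where $l\leq v$ and the $e_i$ belong to a fixed finite set $\mathcal E$ of balanced products.

Let $t$ be a high tensor power of the vector $1\oplus\bigoplus_{e\in\mathcal E}e$.
Its orbit is finite and linearly independent, and its stabilizer fixes each $e\in\mathcal E$.
Let $(gt)^\vee$ be the dual basis of the orbit, extended by zero on the orthogonal complement.
Summing over the orbit, we get finitely many tensors
$$
\sum gt,\qquad\sum(gt)^\vee\otimes gt\otimes gt,\qquad\sum(gt)^\vee\otimes ge\quad(e\in\mathcal E).
$$
They are $G$-invariant, so their components are fixed elements of $\mathcal A$.
Contracting $2l$ of them along a binary tree gives $\sum g(e_1\otimes\dots\otimes e_l)$.
The pairing of this sum with the tensor of $\Lambda$ is $\langle\Lambda\rangle$ times the size of the orbit.
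The lemma now follows from \eqref{eqn:Contract} and the ultrametric inequality.
\end{proof}

\subsection{The canonical commutative algebra}

There is a connected commutative Q-system $A\in\cB$ of dimension $D$ and trivial twist, whose category of modules is $\cC$ \cite{Mueger,DMNO}.
The forgetful functor $F\colon\cB\to\cC$ becomes $X\mapsto X\otimes A$, and every simple object of $\cC$ is a summand of some $F(X)$.
We have $\Hom(FX,FY)=\Hom(X,Y\otimes A)$, and one tensors such morphisms by braiding the $A$-strands to the right and multiplying them.

Normalize the multiplication $\mu$ and unit $\eta$ so that $\mu\mu^*=\id$ and $\eta^*\eta=D$.
Let $\mu_j\colon A^{\otimes j}\to A$ be the iterated product, and call $\eta^*\mu_j$ the \underline{spider} with $j$ legs.
We use the spider with two legs to identify $A$ with its dual.
By the Frobenius relations, every trivalent tree with $j$ legs equals the spider, and has $j-2$ vertices.

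\begin{defn}
An \underline{$A$-diagram} is a ribbon graph made of $A$-colored edges, trivalent vertices $\eta^*\mu_3$, and circles colored by arbitrary objects of $\cB$.
We write $v(\Lambda)$ for its number of trivalent vertices.
\end{defn}

\begin{prop}\label{prop:Sharp}
Every closed $A$-diagram satisfies $|\langle\Lambda\rangle|\leq|D|^{-v(\Lambda)/2}$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:Links} and Lemma \ref{lem:Graphs}, there is a least $R\geq1$ with $|\langle\Lambda\rangle|\leq R^{v(\Lambda)}$ for all closed $A$-diagrams.
Suppose that $\gamma=1/(|D|R^2)$ is less than 1.
We will find a skein relation which removes two vertices at the cost of a factor $D^{-1}$, and use it to decrease $R$.

\emph{Step 1: the relation.}
Let $y\colon F(A)\to\one$ correspond to $\id_A$.
Then $y\circ F(\mu_3)=y^{\otimes3}$, so the image of
$$
\varphi=F(\mu_3)-\id\otimes y\otimes y\colon F(A^{\otimes3})\to F(A)
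$$
lies in $\ker y$, which has dimension $D-1$ in $\cC$.
Thus $\varphi^{\otimes k}$ factors through an $A$-module whose dimension in $\cB$ is $D(D-1)^k$.
Fix $k$ so that this is less than $D^k$.
Then the morphism
$$
\Phi=(\id\otimes\eta^*)\circ\varphi^{\otimes k}\circ(\id\otimes\eta)\colon A^{\otimes3k}\to A^{\otimes k}
$$
in $\cB$ is not surjective.
Let $f$ be the projection onto the orthogonal complement of its image.
Then $\Tr(f)\neq0$.
As $f$ is a polynomial in $\Phi\Phi^*$, it is a linear combination of $A$-diagrams.
Expanding $f\Phi=0$ gives
\begin{equation}\label{eqn:Skein}
f\circ\mu_3^{\otimes k}=D^{-1}\sum_{\emptyset\neq S\subseteq\{1,\dots,k\}}\pm f\circ\Phi_S.
\end{equation}
Here $\Phi_S$ applies $\mu_3$ to the $i$-th triple of inputs if $i\notin S$.
If $i\in S$, it passes the first input of the triple to the output, and sends the other two to a common spider with $2\,\#S$ legs.
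So $\Phi_S$ has $2k-2$ vertices, while $\mu_3^{\otimes k}$ has $2k$.

Since $\mu_j=\mu_3\circ(\mu_{j-2}\otimes\id\otimes\id)$, we can apply \eqref{eqn:Skein} to $f\circ(\mu_{j_1}\otimes\dots\otimes\mu_{j_k})$ whenever all $j_i\geq3$.
By naturality of the braiding, each resulting term contains a subdiagram of the same form, with each $j_i$ unchanged or lowered by 2.
Starting from $f\circ\mu_{j+1}^{\otimes k}$, we can therefore apply the relation $\lfloor j/2\rfloor$ times.

\emph{Step 2: inserting $f$.}
By \eqref{eqn:Kirby}, $\Omega_A=D\eta\eta^*$, so
$$
\mu_{j+1}\circ(\id_A\otimes\Omega_{A^{\otimes j}})=D\cdot\id_A\otimes\eta^*\mu_j.
$$
Take the $k$-th tensor power, compose with $f$, and close up the $k$ strands $\id_A$, passing over the others.
The right hand side becomes $D^k\Tr(f)(\eta^*\mu_j)^{\otimes k}$.
So, up to a scalar independent of $j$, we may replace $k$ spiders with $j$ legs by a combination of diagrams containing $f\circ\mu_{j+1}^{\otimes k}$, with algebraic integer coefficients.
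This adds $2k$ vertices, besides those in $f$.

Let $\Lambda$ be a closed $A$-diagram with $v$ vertices, lying in $c$ connected components.
Collapse a spanning tree in each of these components to a spider.
The numbers of legs are even, and add up to $v+2c$.
Take $k$ disjoint copies of $\Lambda$.
For each component, bring the $k$ copies of its spider together by an isotopy, insert $f$, and apply Step 1.
Then expand the $c$ copies of $f$, and bound each closed diagram using the definition of $R$.
Each use of \eqref{eqn:Skein} gains a factor $\gamma$, so the ultrametric inequality gives
\begin{equation}\label{eqn:Gain}
|\langle\Lambda\rangle|^k\leq C^cR^{kv}\gamma^{v/2},
\end{equation}
where $C$ does not depend on $\Lambda$.

\emph{Step 3: removing the constant.}
Cut a non-separating edge in each of the $c$ components.
This presents $\Lambda$ as the trace of an $A$-diagram $t\in\End(A^{\otimes c})$.
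The trace of $t^j$ is a closed $A$-diagram with $jv$ vertices, which again lie in $c$ components.
Applying \eqref{eqn:Gain} to these diagrams and using \eqref{eqn:Radius}, we get $|\langle\Lambda\rangle|\leq(R\gamma^{1/(2k)})^v$.
Since $\gamma<1$ forces $R>1$, this contradicts the minimality of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Divides}]
For $X\in\cB$, let $\Pi_X$ be the projection in $\cC$ onto the $\one$-isotypic part of $F(X)$.
Write $\Pi_X=\sum w_\alpha w_\alpha^*$, where the $w_\alpha\colon A\to X\otimes A$ are isometric module maps.
The vectors $u_\alpha=w_\alpha\eta$ form an orthogonal basis of $\Hom(\one,X\otimes A)$ with $u_\alpha^*u_\alpha=D$.
So $\Omega_{X\otimes A}=D\sum u_\alpha u_\alpha^*$ by \eqref{eqn:Kirby}.
Since $w_\alpha=(\id_X\otimes\mu)(u_\alpha\otimes\id_A)$, we get
$$
D\,\Pi_X=(\id_X\otimes\mu)(\Omega_{X\otimes A}\otimes\id_A)(\id_X\otimes\mu^*).
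$$
The right hand side has two trivalent vertices and algebraic integer coefficients.

Choose $Z\in\cB$ such that $V$ is a summand of $F(Z)$, and consider the endomorphism
$$
t=D^2\,(\Pi_{Z\otimes\overline Z}\otimes\id)(\id\otimes\Pi_{\overline Z\otimes Z})
$$
of $F(Z\otimes\overline Z\otimes Z)$.
On the summand $V\otimes\overline V\otimes V$, the two projections are the Jones projections, so $D^2/d_V^2$ is an eigenvalue of $t$.
The trace of $t^j$ in $\cB$ is a combination of closed $A$-diagrams with $4j$ vertices, with algebraic integer coefficients.
By Proposition \ref{prop:Sharp} and \eqref{eqn:Radius}, $|D^2/d_V^2|\leq|D|^{-2}$, that is, $|D^2/d_V|\leq1$.
\end{proof}

\section{Bounding supertransitivity}\label{sec:Main}

We return to $\cP_\bullet$ with $n\geq n_0$, and $|\cdot|$ is again the usual absolute value.
By Theorem \ref{thm:Depth}, the even part $\cC$ is a unitary fusion category.
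So $I=[3]+1$ is a real cyclotomic integer \cite{ENO}; let $h$ be its degree.
Put $Q=q^2$.
Since $Q+Q^{-1}=I-2$, the number $Q$ is an algebraic unit of degree at most $2h$.
Let $H$ be its \underline{Weil height}, the average of $\log^+|z|$ over the conjugates $z$ of $Q$.

Amoroso and Zannier \cite{AZ} proved that a nonzero algebraic number of bounded degree over an abelian extension of $\mathbb Q$ is either a root of unity, or has height bounded below by a positive constant.
Together with $I\leq Q^{10}$, this gives
\begin{equation}\label{eqn:Height}
H\geq c\qquad\text{and}\qquad H\geq\frac{\log Q}{2h}\geq\frac{\log I}{20h}.
\end{equation}
The next argument is related to Silverman's work on cyclotomic polynomials taking unit values \cite{Silverman}.

\begin{prop}\label{prop:Lower}
If $n\geq\max(n_0,24h)$, then $\log D\geq cn^2H$.
\end{prop}
\begin{proof}
Let $k$ be odd with $n/3<k\leq n$, and let $\Phi_k$ be the $k$-th cyclotomic polynomial.
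The object $\jw{k-1}$ of $\cC$ is simple, and its dimension $[k]$ is a unit times $(Q^k-1)/(Q-1)$.
By Theorem \ref{thm:Divides}, $\Phi_k(Q)$ divides $D^2$.
None of these $k$ divides another, so the $\Phi_k$ have pairwise resultants $\pm1$, and the $\Phi_k(Q)$ are pairwise coprime.
Hence the product of any set of them divides $D^2$.

Call $k$ \underline{good} if every conjugate of $Q$ is at distance at least $n^{-2}$ from every primitive $k$-th root of unity.
Distinct roots of unity of order at most $n$ are at least $4n^{-2}$ apart, so each conjugate spoils at most one $k$.
Thus there are at least $n/3-1-2h\geq n/6$ good $k$.

Let $\varphi$ be Euler's function, and let $d(k)$ be the number of divisors of $k$.
We claim that if $k$ is good and $z$ is a conjugate of $Q$, then
\begin{equation}\label{eqn:Cyclotomic}
\log|\Phi_k(z)|\geq\varphi(k)\log^+|z|-Cd(k)\log n.
\end{equation}
If a complex number $z$ is at distance at least $n^{-2}$ from all $k$-th roots of unity, then
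$$
cn^{-2}\leq\frac{|z^j-1|}{\max(1,|z|)^j}\leq2\qquad\text{for all }j\mid k,
$$
and \eqref{eqn:Cyclotomic} follows by M\"obius inversion.
On the disk of radius $n^{-2}$ about a non-primitive $k$-th root of unity, $\Phi_k$ has no zero and $\varphi(k)\log^+|z|\leq1$.
There, \eqref{eqn:Cyclotomic} follows from the minimum modulus principle.

Every conjugate of $D$ has absolute value at most $D$, since dimensions are Perron-Frobenius eigenvalues of integer matrices.
The nonzero algebraic integer $D^2/\prod_{k\text{ good}}\Phi_k(Q)$ has norm at least 1 in absolute value.
So averaging \eqref{eqn:Cyclotomic} over conjugates gives
$$
2\log D\geq H\sum_{k\text{ good}}\varphi(k)-Cn\log^2n.
$$
Since $\sum_{k\leq n}k/\varphi(k)\leq Cn$, the Cauchy-Schwarz inequality shows that $\sum_{k\text{ good}}\varphi(k)\geq cn^2$.
As $H\geq c$ and $n\geq n_0$, the first term dominates.
\end{proof}

\begin{thm}\label{thm:Main}
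There are absolute constants $n_0$ and $C$ with the following property.
Let $\cP_\bullet\neq\TL_\bullet$ be a subfactor planar algebra of index $I>4$ with supertransitivity $n-1$, where $n\geq n_0$.
Then $I$ is an algebraic integer, and its degree $h$ satisfies
$$
n\leq C\left(h+\sqrt{h\log I}\right).
$$
\end{thm}
\begin{proof}
We saw above that $I$ is an algebraic integer, and we may assume $n\geq24h$.
By \eqref{eqn:Height}, Proposition \ref{prop:Lower} and Theorem \ref{thm:Depth},
$$
\frac{cn^2\log I}{h}\leq\log D\leq C(n+\log I)\log I.
$$
Thus $n^2\leq Ch(n+\log I)$, which gives the result.
\end{proof}

\begin{cor}\label{cor:Mahler}
Under the same hypotheses, the supertransitivity and the depth of $\cP_\bullet$ are both at most $C\log M(I)$.
\end{cor}
\begin{proof}
We have $\log I\leq\log M(I)$.
By Schinzel's theorem \cite{Schinzel}, a totally real algebraic integer of degree $h$ other than $0,\pm1$ has Mahler measure at least $\big(\frac{1+\sqrt5}2\big)^{h/2}$.
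So $h\leq C\log M(I)$, and we apply Theorems \ref{thm:Main} and \ref{thm:Depth}.
\end{proof}

\begin{rem}\label{rem:Open}
A sequence of subfactors above index 4 with $n\to\infty$ is not ruled out, but each of its late terms must have either $h\geq cn$ or $I\geq\exp(cn^2/h)$.
The first possibility survives because conjugates of $Q$ could lie very close to roots of unity.
The second survives because the chains of Section \ref{sec:Depth} must be long enough for their number to exceed a power of $q$.
We have not tried to optimize $n_0$ or $C$, and the values from our proof are far too large to improve the classification at small index.
\end{rem}

\end{document}
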